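\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\title[Sums of nilpotent Lie algebras]{Higher derived brackets and sums of two nilpotent Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem*{kreknin}{Kreknin's theorem}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\theoremstyle{remark}
\newtheorem{ex}{Example}[section]
\newtheorem{rem}{Remark}[section]

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
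\newcommand{\cT}{{\mathcal T}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fn}{{\mathfrak n}}

\begin{document}

\begin{abstract}
We prove that a Lie algebra of characteristic zero which is the sum of
two nilpotent subalgebras is solvable, and that its derived length is
bounded in terms of the two nilpotency classes. No restriction is put
on the dimension. This answers, in characteristic zero, a question
asked by Kegel in 1963. The proof starts from a projector on one of
the summands, whose higher derived brackets describe the action of the
algebra on the ideal generated by the centre of the other summand. If
one summand is Abelian, the result holds in every characteristic
except two, with an explicit bound. We give applications to post-Lie
algebras and to products of nilpotent groups.
\end{abstract}

\maketitle

\noindent {\small\textbf{Keywords:} Derived bracket, nilpotent Lie
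algebra, sum of subalgebras, derived length, Kegel's problem, post-Lie
algebra}

\section{Introduction}

A group which is a product of two Abelian subgroups is metabelian, by
a theorem of It\^o~\cite{ito}. A finite group which is a product of
two nilpotent subgroups is solvable, by the theorem of Wielandt and
Kegel~\cite{wielandt, kegel:groups}. In 1963 Kegel~\cite{kegel:rings}
proved that an associative ring which is a sum of two nilpotent
subrings is nilpotent, and asked whether a Lie ring which is a sum of
two nilpotent subrings must be solvable. For finite-dimensional
algebras the answer is known. It is positive in characteristic zero
(Goto~\cite{goto}) and in odd characteristic
(Panyukov~\cite{panyukov}; see also Zusmanovich~\cite{zusmanovich}),
and negative in characteristic two (Petravchuk~\cite{petravchuk88}).
These proofs depend on finite dimension and do not bound the derived
length in terms of the two classes. To the best of our knowledge, the
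question for algebras of arbitrary dimension has remained open in
every characteristic other than two, even when one of the summands is
Abelian.

In this paper we answer it in characteristic zero. We show that there
is a function $d(v,c)$ such that every Lie algebra $L=V+K$, where $V$
and $K$ are nilpotent subalgebras of classes at most $v$ and $c$, has
derived length at most $d(v,c)$. The bound has content even for
finite-dimensional nilpotent $L$, where solvability is not an issue.

We state one lemma in terms of the construction of higher derived brackets due
to Th.~Voronov~\cite{voronov}. It attaches to a projector $P$ on a
subalgebra $V\subset L$ and to an element $\D\in L$ the operations
\begin{equation*}
\{a_1,\ldots,a_n\}_{\D}=P[\ldots[[\D,a_1],a_2],\ldots,a_n]
\end{equation*}
on $V$. In~\cite{voronov} they serve to build homotopy algebras. We use
them as the Taylor coefficients of $\D$. If a vector $y$ in an
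$L$-module is annihilated by $K$, these brackets express the action of
any $\D$ on the module generated by $y$ through the action of $V$
alone. We take for $y$ a longest non-vanishing commutator in $K$ and
draw two conclusions. First, the derived series of $L$ descends at
least as fast as the series $[V,L]\supset[V,[V,L]]\supset\ldots\,$, up
to a constant factor. Second, after a localization, $L$ acts on the
module generated by $y$ by block matrices of finite size, and the
terms of the latter series eventually have zero diagonal blocks. A
theorem of Kreknin on graded Lie algebras then finishes the proof.

Section~\ref{secsetup} contains the setup and two lemmas. The main
theorem is stated and proved in Section~\ref{secmain}, and
Section~\ref{secappl} gives applications. In Section~\ref{secabel} we
take $V$ Abelian, which is the setting of~\cite{voronov}, and obtain by
a separate argument an explicit bound valid in every characteristic
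except two. In Section~\ref{secdiscuss} we discuss related works and
the questions that remain.

\medskip
\textit{Terminology and notation.} Long commutators are left-normed:
$[x_1,\ldots,x_n]=[[x_1,\ldots,x_{n-1}],x_n]$. The lower central
series is $L=\gamma_1(L)\supset\gamma_2(L)\supset\ldots\,$, and
`class $\leq c$' means $\gamma_{c+1}(L)=0$. The derived series is
$L=L^{(0)}\supset L^{(1)}\supset\ldots\,$. The space $L^{(k)}$ is
spanned by the values of the word $\delta_k$ in $2^k$ variables, where
$\delta_0=x$ and $\delta_{k+1}$ is the commutator of two copies of
$\delta_k$ in disjoint variables. A dot denotes the action of a Lie
algebra, or of its enveloping algebra, on a module; in particular
$a\cdot x=[a,x]$ for $x\in L$.

\section{Setup and preliminaries}\label{secsetup}

Let $L=V+K$ be a Lie algebra over a field, where $V$ and $K$ are
subalgebras of classes $\leq v$ and $\leq c$. The sum need not be
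direct. Choose in $K$ a linear complement to $V$. Let $P$ be the
projector on $V$ along this complement, and put $Q=1-P$. Then
\begin{gather}
P^2=P,\qquad P[Px,Px']=[Px,Px'],\label{eqproj}\\
[Px_0,\ldots,Px_v]=0,\qquad [Qx_0,\ldots,Qx_c]=0.\label{eqnilp}
\end{gather}
Conversely, let a linear operator $P$ on a Lie algebra $L$
satisfy~\eqref{eqproj} and~\eqref{eqnilp}. Then $L=V+K$, where
$V=P(L)$ is a subalgebra of class $\leq v$ and the subalgebra $K$
generated by $Q(L)$ has class $\leq c$. Thus our algebras, taken
together with $P$, form a variety defined by multilinear identities.
In particular, there are free algebras in this variety.

\begin{ex}\label{exfields}
Let $L$ be a Lie algebra of formal vector fields on a vector space $V$
that contains the constant fields, and let $P$ be the evaluation at
the origin. This is the first example in~\cite{voronov}. It satisfies
\eqref{eqproj} and~\eqref{eqnilp} with $v=1$ if the isotropy algebra
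$K=\Ker P$ has class $\leq c$.
\end{ex}

\begin{ex}
Let a nilpotent algebra $V$ act in any way by derivations on a
nilpotent algebra $K$, and let $L=K\rtimes V$. This shows that the
hypotheses do not force either summand to act nilpotently on $L$.
\end{ex}

\begin{de}
The \textit{$n$-th derived bracket} of an element $\D\in L$ is the
operation
\begin{equation*}
\{a_1,\ldots,a_n\}_{\D}:=P[\D,a_1,\ldots,a_n]
\end{equation*}
on $V$. Here $n\geq0$, and for $n=0$ the bracket is the element $P\D$.
\end{de}

For Abelian $V$ this is the definition of~\cite{voronov}, and the
brackets are symmetric. In general we keep the arguments in their
given order.

Denote by $U$ the enveloping algebra of $V$, by $I\subset U$ its
augmentation ideal, and by $U_n$ the span of the products of at most
$n$ elements of $V$.

\begin{lem}\label{lemtaylor}
Let $y$ be a vector in an $L$-module such that $K\cdot y=0$. Then for
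$\D\in L$ and $a_1,\ldots,a_n\in V$,
\begin{equation}\label{eqtaylor}
\D\cdot a_1\cdots a_n\cdot y=
\sum a_{j_1}\cdots a_{j_l}\cdot\{a_{i_1},\ldots,a_{i_k}\}_{\D}\cdot y,
\end{equation}
where the sum is over all splittings of $\{1,\ldots,n\}$ into
$i_1<\ldots<i_k$ and $j_1<\ldots<j_l$. Consequently,
\begin{equation}\label{eqfirstorder}
L\cdot U_n\cdot y\subset U_{n+1}\cdot y
\qquad\text{and}\qquad L\cdot U\cdot y=I\cdot y.
\end{equation}
\end{lem}
\begin{proof}
Induction on $n$ gives, in the enveloping algebra of $L$,
\begin{equation*}
\D a_1\cdots a_n=\sum a_{j_1}\cdots a_{j_l}\,[\D,a_{i_1},\ldots,a_{i_k}].
\end{equation*}
Apply this to $y$ and use $x\cdot y=Px\cdot y$. Each term on the right
of~\eqref{eqtaylor} contains at least one and at most $n+1$ factors
from $V$, which gives~\eqref{eqfirstorder}.
\end{proof}

We shall often use the formula
\begin{equation}\label{eqleibniz}
T^mA=\sum_j\binom mj(\ad T)^j(A)\,T^{m-j},
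\end{equation}
valid for any two operators. It shows that if $(\ad T)^jA=0$ for some
$j$, then $A$ preserves the space of vectors annihilated by powers of
$T$. The next lemma is an elementary statement of Engel type.

\begin{lem}\label{lemengel}
Suppose that the characteristic is zero and $v,N\geq1$. Let $h$ be a
vector in a $V$-module such that $a^N\cdot h=0$ for all $a\in V$. Then
$I^{N'}\cdot h=0$, where $N'=(Nv)^v$.
\end{lem}
\begin{proof}
By polarization, the symmetrized product of any $N$ elements of $V$
annihilates $h$. Hence $U_N\cdot h=U_{N-1}\cdot h$, and so the module
$M=U\cdot h$ equals $U_{N-1}\cdot h$. Since $(\ad a)^v=0$ on $V$,
formula~\eqref{eqleibniz} gives $a^m\cdot a_1\cdots a_j\cdot h=0$ for
$m\geq N+j(v-1)$. Therefore $a^n=0$ on $M$ for all $a\in V$, where
$n=Nv$.

We deduce $I^{n^v}\cdot M=0$ by induction on the class. The elements
of $Z=\gamma_v(V)$ commute, so polarization gives $Z^n\cdot M=0$. The
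$n$ quotients $Z^j\cdot M/Z^{j+1}\cdot M$ are modules over $V/Z$, and
each of them is annihilated by $I^{n^{v-1}}$.
\end{proof}

Apart from Hilbert's basis theorem and Nullstellensatz, the proof of
the main theorem uses one external result.

\begin{kreknin}[\cite{kreknin}; see also~\cite{khukhro}]
A $\ZZ/n\ZZ$-graded Lie ring whose component of degree zero vanishes
is solvable.
\end{kreknin}

The same conclusion holds for a Lie ring graded by $\ZZ^r$ that has
finitely many non-zero components, none of them in degree zero.
Indeed, some homomorphism $\ZZ^r\to\ZZ/n\ZZ$ is non-zero on all the
degrees that occur.

\section{Main theorem}\label{secmain}

\begin{thm}\label{thmmain}
For all $v,c\geq0$ there is a number $d(v,c)$ with the following
property. If a Lie algebra $L$ over a field of characteristic zero is
the sum of two subalgebras of classes $\leq v$ and $\leq c$, then
$L^{(d(v,c))}=0$.
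\end{thm}

The proof is by induction on $v+c$. There is nothing to prove if $v$
or $c$ is zero. The statement is symmetric, so we assume
\begin{equation*}
1\leq v\leq c,
\end{equation*}
that is, we project on the summand of smaller class. Put $d=d(v,c-1)$.

Every algebra in question is an algebra over $\QQ$. Hence it is enough
to prove solvability of the free algebra over $\QQ$, on generators
$z_0,z_1,z_2,\ldots\,$, in the variety~\eqref{eqproj},
\eqref{eqnilp}. Until the end of the proof $L$ denotes this algebra,
$V=P(L)$, and $K$ is the subalgebra generated by $Q(L)$.

We begin by comparing the derived series with the action of $V$.

\begin{lem}\label{lemdepth}
$L^{(n(d+1))}\subset I^n\cdot L$ for all $n\geq1$.
\end{lem}
\begin{proof}
Let $H$ be a subalgebra containing $V$. Then $H=V+(K\cap H)$, and $H$
is stable under $P$. The space $Y(H)=\gamma_c(K\cap H)$ commutes with
$K\cap H$. By Lemma~\ref{lemtaylor} applied to $H$, the space
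$U\cdot Y(H)$ is an ideal of $H$, and so is
\begin{equation*}
N(H):=I\cdot Y(H)=[H,U\cdot Y(H)].
\end{equation*}
The quotient $H/U\cdot Y(H)$ is a sum of subalgebras of classes
$\leq v$ and $\leq c-1$. Hence $H^{(d)}\subset U\cdot Y(H)$ and
$H^{(d+1)}\subset N(H)$.

Put $H_1=L$, $N_n=N(H_n)$ and $H_{n+1}=V+N_n$. These $H_n$ are
subalgebras containing $V$, and by induction
$L^{(n(d+1))}\subset N_n$. Since $N_n$ is an ideal of $H_{n+1}$,
\begin{equation*}
Y(H_{n+1})\subset\gamma_c(H_{n+1})\subset\gamma_c(V)+N_n.
\end{equation*}
Now $I\cdot\gamma_c(V)=0$, because $v\leq c$. Therefore
$N_{n+1}\subset I\cdot N_n$. As $N_1\subset I\cdot L$, we get
$N_n\subset I^n\cdot L$.
\end{proof}

Consider next the space $\cM=\Hom(L^{\otimes c},L)$ of multilinear
maps. It is an $L$-module, with $L$ acting on the values of a map. The
element $y\in\cM$ given by
\begin{equation*}
y(x_1,\ldots,x_c)=[Qx_1,\ldots,Qx_c]
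\end{equation*}
satisfies $K\cdot y=0$, and its values span $\gamma_c(K)$. An element
$a\in V$ also acts on each argument:
\begin{equation*}
(a^{(i)}\varphi)(x_1,\ldots,x_c)=\varphi(x_1,\ldots,[a,x_i],\ldots,x_c).
\end{equation*}
The operators $a^{(1)},\ldots,a^{(c)}$ commute with one another and
with the action of $L$. For $f$ in the ring $R=\QQ[t_1,\ldots,t_c]$ we
write $f_a=f(a^{(1)},\ldots,a^{(c)})$. For a subset
$S\subset\{1,\ldots,c\}$, possibly empty, put $t_S=\sum_{i\in S}t_i$.

\begin{lem}\label{lemalg}
For every $a\in V$ and $n\geq0$, the space $U_n\cdot y$ is annihilated
by the operator
\begin{equation*}
\prod_S\bigl(a-(t_S)_a\bigr)^{(c+n)v}.
\end{equation*}
\end{lem}
\begin{proof}
Expanding $Q=1-P$, we get $y=\sum_S\pm y_S$. Here $y_S$ is the
commutator whose $i$-th entry is $x_i$ for $i\in S$ and $Px_i$ for
$i\notin S$. Let $a_1,\ldots,a_m\in V$ with $m\leq n$. By the Leibniz
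rule, $a-(t_S)_a$ acts on $a_1\cdots a_m\cdot y_S$ as a sum of
commuting operations, each of which applies $\ad a$ to one of the
$a_j$ or to one of the entries $Px_i$. There are at most $c+n$ such
places, and they are occupied by elements of $V$, on which
$(\ad a)^v=0$. Hence the factor with index $S$ annihilates
$U_n\cdot y_S$. The factors commute, and the lemma follows.
\end{proof}

Define ideals $\fa_0\subset\fa_1\subset\ldots$ in $R$ by
\begin{equation*}
\fa_k=\{f\in R\mid f_a(x\cdot y)=0\ \text{ for all }a\in V,\ x\in L^{(k)}\}.
\end{equation*}
The chain stabilizes, say $\fa_k=\fa$ for $k\geq k_0$. Our aim is to
show that $\fa=R$. \emph{Assume that $\fa\neq R$}, and make the
following choices.

Let $\fp$ be a minimal prime over $\fa$. In the space of linear forms
in $t_1,\ldots,t_c$, choose a complement to the forms lying in $\fp$,
and let $\alpha_S$ be the component of $t_S$ in this complement. Let
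$\Lambda$ be the finite set of all differences $\alpha_S-\alpha_{S'}$.
It contains $0$, and no non-zero difference of its elements lies in
$\fp$. Choose $g\in R\setminus\fp$ that is divisible by all these
non-zero differences and belongs to all the other minimal primes over
$\fa$. Then, over $\overline{\QQ}$,
\begin{equation}\label{eqzeros}
t_S=\alpha_S\ \text{ for all $S$, at every zero of $\fa$ where $g\neq0$.}
\end{equation}
Finally, put
\begin{equation*}
W=L^{(k_0)}\cdot y,\qquad
G=g\prod_{\lambda\in\Lambda\setminus\{0\}}(\tau-\lambda)\in R[\tau].
\end{equation*}
Notice that $W\subset U_1\cdot y$ by~\eqref{eqfirstorder}, and that
$f_aW=0$ for $f\in\fa$ and $a\in V$. Also $K\cdot W\subset W$, because
$L^{(k_0)}$ is an ideal and $K\cdot y=0$. Hence $U\cdot W$ is an
$L$-submodule of $\cM$.

Let $\cH=\Hom(L,\cM)$. For $w\in W$ define $h_w\in\cH$ by
$h_w(x)=x\cdot w$. The operators $a^{(i)}$ act on $\cH$ through $\cM$,
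and they commute with the operators $a'^{\sharp}h=h\circ\ad a'$, for
all $a,a'\in V$. For $F\in R[\tau]$ we write
$F_a=F(a^{(1)},\ldots,a^{(c)},a^{\sharp})$.

\begin{lem}\label{lemident}
There is $N\geq1$ such that $G_a^N(a^{\sharp})^Nh_w=0$ for all
$a\in V$ and $w\in W$.
\end{lem}
\begin{proof}
Fix $a$, $w$ and $x\in L$. Define a linear map
$\Psi\colon R[s,s']\to\cM$ by
\begin{equation*}
\Psi(f\,s^is'^j)=f_a\,(a^i\cdot x\cdot a^j\cdot w).
\end{equation*}
Then $(F_ah_w)(x)=\Psi\bigl(F|_{\tau=s-s'}\bigr)$. Put
$\pi_n(s)=\prod_S(s-t_S)^{(c+n)v}$, and let $D$ be the degree of the
monic polynomial $\pi_1$.

We claim that $\Psi$ vanishes on the ideal generated by $\fa$,
$\pi_1(s')$ and $\pi_{D+1}(s)$. For $\fa$ this is clear. For
$\pi_1(s')$ it follows from Lemma~\ref{lemalg}, since
$w\in U_1\cdot y$. Modulo $\pi_1(s')$, every polynomial has degree
less than $D$ in $s'$. For $j<D$ we have
$x\cdot a^j\cdot w\in U_{D+1}\cdot y$ by~\eqref{eqfirstorder}, so
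Lemma~\ref{lemalg} applies again. This proves the claim.

By~\eqref{eqzeros}, at every zero of this ideal either $g=0$ or $s-s'$
equals the value of some $\lambda\in\Lambda$. By the Nullstellensatz,
the ideal contains a power of $(\tau G)|_{\tau=s-s'}$. The ideal does
not depend on $a$, $w$ or $x$, so neither does the exponent.
\end{proof}

From now on we fix the element $b=Pz_0\in V$. We also put $N'=(Nv)^v$.
An element $u\in U$ is regarded as an operator on $L$.

\begin{lem}\label{lemtorsion}
For all $w\in W$ and $u\in I^{N'}$, the element $h_w\circ u\in\cH$ is
annihilated by a power of $G_b$.
\end{lem}
\begin{proof}
Let $\cA$ be the algebra of operators on $\cH$ generated by all the
$a^{(i)}$ and $a^{\sharp}$ with $a\in V$. Since $V$ is nilpotent, the
commuting derivations $\ad b^{(i)}$ and $\ad b^{\sharp}$ of $\cA$ are
nilpotent on the generators, hence locally nilpotent. Left and right
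multiplications by the $b^{(i)}$ and $b^{\sharp}$ generate a
commutative ring of operators on $\cA$. In this ring $\ad G_b$ lies in
the ideal generated by the $\ad b^{(i)}$ and $\ad b^{\sharp}$. Hence
$\ad G_b$ is locally nilpotent too. By~\eqref{eqleibniz}, the space
$\cT\subset\cH$ of elements annihilated by powers of $G_b$ is an
$\cA$-submodule. The operator $G_b$ is injective on $\cH/\cT$.

Let $a\in V$. Lemma~\ref{lemident} applied to $b+\e a$ gives
\begin{equation*}
G_{b+\e a}^N\,(b^{\sharp}+\e a^{\sharp})^Nh_w=0.
\end{equation*}
This holds for all $\e\in\QQ$, hence as an identity of polynomials in
$\e$. The constant term of $G_{b+\e a}$ is $G_b$, so $G_{b+\e a}$ is
injective on $(\cH/\cT)[\e]$ and can be cancelled there. Taking the
coefficient of $\e^N$, we obtain $(a^{\sharp})^Nh_w\in\cT$. It remains
to apply Lemma~\ref{lemengel} to the representation
$a\mapsto-a^{\sharp}$ of $V$ on $\cH/\cT$.
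\end{proof}

Make $\cM$ an $R$-module by $f\mapsto f_b$, and localize it at $g$.
We get a module $\cM[g^{-1}]$ over $C=R[g^{-1}]$, on which $L$ acts
$C$-linearly. Let $E$ be the $C$-span of the image of $U\cdot W$. It
is an $L$-submodule annihilated by $\fa$.

By Lemma~\ref{lemalg}, the operator $\prod_S(b-t_S)$ is locally
nilpotent on $E$. By~\eqref{eqzeros} and the Nullstellensatz, so is
$\prod_{\alpha}(b-\alpha)$, where $\alpha$ runs over the distinct
forms $\alpha_S$. Their differences are invertible in $C$. Hence
\begin{equation*}
E=\bigoplus_{\alpha}E_{\alpha},
\end{equation*}
where $b-\alpha$ is locally nilpotent on $E_{\alpha}$. Each
$E_{\alpha}$ is stable under $V$, by~\eqref{eqleibniz}.

Every $C$-linear operator $T$ on $E$ splits as
$T=\sum_{\lambda\in\Lambda}T_{\lambda}$, with
$T_{\lambda}E_{\alpha}\subset E_{\alpha+\lambda}$. On $E_{\alpha}$ we
have
\begin{equation*}
(\ad b-\lambda)T_{\lambda}
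=(b-\alpha-\lambda)T_{\lambda}-T_{\lambda}(b-\alpha).
\end{equation*}
Any finite set of vectors lies in a $b$-stable finitely generated
$C$-submodule, and $(\ad b-\lambda)^mT_{\lambda}$ vanishes on this
submodule for large $m$. This gives the following statement.

\begin{itemize}
\item[$(*)$] Let $T$, an element $\mu\in\Lambda$ and a finite set of
vectors be given, and let $m$ be large. Let $p\in C[\tau]$ be
congruent to $1$ modulo $(\tau-\mu)^m$ and to $0$ modulo
$(\tau-\lambda)^m$ for all $\lambda\in\Lambda\setminus\{\mu\}$. Then
$T_{\mu}$ and $p(\ad b)T$ agree on the given vectors.
\end{itemize}
Such polynomials $p$ exist by the Chinese remainder theorem, since the
non-zero differences of elements of $\Lambda$ are invertible in $C$.
We use the same letter for an element $x\in L$ and for its operator on
$E$. Thus $x_0$ is the block-diagonal part of $x$.

\begin{lem}\label{lemdiag}
If $x\in I^{N'}\cdot L$, then $x_0=0$.
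\end{lem}
\begin{proof}
Let $U$ act on operators by iterated commutators. Since $V$ preserves
the blocks, $u\cdot(T_0)=(u\cdot T)_0$.

Let $u\in I^{N'}$, $x\in L$ and $w\in W$. By Lemma~\ref{lemtorsion}
there is $m_0$ such that
\begin{equation*}
\bigl(u\cdot(p(\ad b)x)\bigr)\,w=0\quad\text{in }E
\end{equation*}
for every $p\in C[\tau]$ divisible by $G^{m_0}$. For $\mu=0$ and
$m\geq m_0$, the polynomials in $(*)$ are divisible by $G^{m_0}$. The
vector $(u\cdot T)w$ depends only on the values of $T$ on a finite set
of vectors, determined by $u$ and $w$. Hence $(*)$ gives
$(u\cdot x)_0\,w=(u\cdot x_0)\,w=0$.

Thus the operators $x_0$ with $x\in I^{N'}\cdot L$ annihilate $W$.
They form a space stable under commutators with $V$. Therefore they
annihilate $U\cdot W$, and hence $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
By Lemma~\ref{lemdepth}, we have $L^{(k_1)}\subset I^{N'}\cdot L$ for
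some $k_1$. Let $\fg'$ be the $C$-span of the operators on $E$ defined
by elements of $L^{(k_1)}$. It is a Lie algebra stable under $\ad b$.
Let $\fg$ consist of the $C$-linear operators that agree, on each
finite set of vectors, with some element of $\fg'$. This is again a
Lie algebra, because $[T,T']e$ depends only on the values of $T$ on
$e$, $T'e$ and of $T'$ on $e$, $Te$.

For $T\in\fg$, the vector $T_{\lambda}e$ depends only on the values of
$T$ on the components of $e$. Hence $T_{\lambda}\in\fg$ by $(*)$, and
$T_0=0$ by Lemma~\ref{lemdiag}. So $\fg$ is graded by the free Abelian
group spanned by $\Lambda$, and all its non-zero components have
degrees in the finite set $\Lambda\setminus\{0\}$. By Kreknin's
theorem $\fg$ is solvable. Therefore $L^{(k)}\cdot E=0$ for some
$k\geq k_0$.

Since $L^{(k+1)}\cdot y\subset L^{(k)}\cdot W$, every element of
$L^{(k+1)}\cdot y$ vanishes in $\cM[g^{-1}]$. In particular, for some
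$m$,
\begin{equation*}
g_b^m\bigl(\delta_{k+1}(z_1,z_2,\ldots)\cdot y\bigr)=0.
\end{equation*}
Evaluate this multilinear map on $c$ further free generators. As
$b=Pz_0$, the result is an identity of our variety. It remains true
when $b$ is replaced by any element of $V$ and the other generators by
any elements of $L$. Hence $g^m\in\fa_{k+1}=\fa\subset\fp$, contrary
to the choice of $g$.

We conclude that $\fa=R$, that is, $L^{(k_0)}\cdot y=0$. The
centralizer of $L^{(k_0)}$ is therefore an ideal containing
$\gamma_c(K)$. By the inductive hypothesis it contains $L^{(d)}$. So
$[L^{(k_0)},L^{(d)}]=0$, and $L$ is solvable.
\end{proof}

\begin{cor}\label{corsuper}
Theorem~\ref{thmmain} holds for Lie superalgebras, with the same
function $d(v,c)$.
\end{cor}
\begin{proof}
Apply the theorem to the Grassmann envelope of $L$. It is the sum of
the envelopes of the two summands.
\end{proof}

\begin{cor}\label{corlargep}
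There is a number $p_0(v,c)$ with the following property. Let $L$ be a
Lie ring annihilated by a power of a prime $p>p_0(v,c)$, for example a
Lie algebra of characteristic $p$. If $L$ is the sum of two subrings
of classes $\leq v$ and $\leq c$, then $L^{(d(v,c))}=0$.
\end{cor}
\begin{proof}
Otherwise there are counterexamples for a sequence of primes tending
to infinity. In a non-principal ultraproduct of them, the ring and
both summands are uniquely divisible, hence are Lie algebras over
$\QQ$. The word $\delta_{d(v,c)}$ does not vanish on this ultraproduct,
which contradicts Theorem~\ref{thmmain}.
\end{proof}

\section{Applications}\label{secappl}

We give three consequences of Theorem~\ref{thmmain} and
Corollary~\ref{corlargep}. In each of them the bound is independent of
the dimension or the order.

\begin{ex}
A \textit{post-Lie structure} on a pair of Lie algebras $(\fg,\fn)$
can be described as an action of $\fg$ on $\fn$ by derivations
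together with a linear bijection $e\colon\fg\to\fn$ such that
\begin{equation*}
e[x,x']=x\cdot e(x')-x'\cdot e(x)+[e(x),e(x')].
\end{equation*}
Such structures arise from simply transitive affine actions of one Lie
group on another~\cite{bdv}. The condition says that the graph of $e$
is a subalgebra of $\fn\rtimes\fg$. This graph is isomorphic to $\fg$
and complementary to $\fg$. Hence, in characteristic zero, if $\fg$ is
nilpotent of class $\leq c$, then $\fn$ is solvable of derived length
at most $d(c,c)$. For finite-dimensional algebras, the solvability of
$\fn$ was observed in~\cite{bdv}.
\end{ex}

\begin{ex}
Let $\Gamma=AB$ be a linear group over a field of characteristic zero,
where $A$ and $B$ are subgroups of classes $\leq v$ and $\leq c$. Then
$\Gamma$ has a subgroup of finite index whose derived length is at
most $d(v,c)$.

Indeed, pass to the Zariski closures over an algebraically closed
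field. The set $\bar A\bar B$ is a dense orbit of $\bar A\times\bar B$
in $\bar\Gamma$, hence is open. Therefore
$\Lie\bar\Gamma=\Lie\bar A+\Lie\bar B$, and the identity component of
$\bar\Gamma$ has derived length at most $d(v,c)$. If $\Gamma$ is a
finitely generated torsion-free nilpotent group, we may take a
unipotent representation. Then $\bar\Gamma$ is connected, and the
bound holds for $\Gamma$ itself, whatever its class.
\end{ex}

\begin{ex}
Let $\Gamma=AB$ be a finite $p$-group of class less than $p$, with $A$
and $B$ as above and $p>p_0(v,c)$. The Lazard correspondence
(see~\cite{khukhro:p}) turns $\Gamma$ into a Lie ring on the same set.
It turns subgroups into subrings and preserves classes and derived
lengths. We have $|A+B|=|A|\,|B|/|A\cap B|=|\Gamma|$, so this ring is
the sum of $A$ and $B$. By Corollary~\ref{corlargep}, the derived
length of $\Gamma$ is at most $d(v,c)$.
\end{ex}

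\section{Case of an Abelian summand}\label{secabel}

The proof above uses characteristic zero in an essential way, and it
gives no formula for $d(v,c)$. When $V$ is Abelian, both drawbacks can
be removed. This covers the algebras of Example~\ref{exfields}.

\begin{thm}\label{thmabel}
Let $L=V+K$ be a Lie algebra over a field of characteristic different
from two, where $V$ is an Abelian subalgebra and $K$ is a subalgebra
of class $\leq c$. Then the derived length of $L$ is at most
$2\cdot3^{c+1}$.
\end{thm}

The theorem is false in characteristic two~\cite{petravchuk88}.

Replacing $V$ by a complement to $V\cap K$ in $V$, we may assume that
$L=V\oplus K$. Then $K=\Ker P$, and $P$ satisfies the axioms
of~\cite{voronov}. We argue by induction on $c$. Let $d_{c-1}$ be a
bound for class $c-1$, with $d_0=1$. Put $Z=\gamma_c(K)$, and let $J$
be the augmentation ideal of the enveloping algebra of $K$.

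Every $K$-submodule $T\subset L$ containing $K$ has the form
$(T\cap V)\oplus K$. Since $V$ is Abelian, $T$ is a subalgebra and
$[T,T]\subset[K,T]+K$. In particular,
\begin{equation}\label{eqjdepth}
L^{(k)}\subset J^k\cdot L+K.
\end{equation}

\begin{lem}\label{lemabel1}
The subalgebra $T=[Z,L]+K$ contains $L^{(2c-1+d_{c-1})}$.
\end{lem}
\begin{proof}
Put
\begin{equation*}
T_1=\{\D\in T\mid[\D,L]\subset T\},\qquad
T_2=\{\D\in T_1\mid[\D,L]\subset T_1\}.
\end{equation*}
In other words, $T_i$ consists of the elements whose derived brackets
of orders at most $i$ take values in $T$. Both spaces are ideals of
$T$, and $Z\subset T_1$. For $a\in T\cap V$ we have $[a,L]=[a,K]$. It
follows first that $a\in T_1$, and then that $a\in T_2$. Hence the
$K$-module $T/T_2$ is a quotient of $K$, and is annihilated by $J^c$.

The commutator defines a map of $K$-modules
\begin{equation*}
L\to\Hom(T_1/T_2,\,T/T_1),
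\end{equation*}
whose target is annihilated by $J^{2c-1}$. Therefore $T_1$ is an ideal
of the subalgebra $H=J^{2c-1}\cdot L+T$. The quotient $H/T_1$ is the
sum of an Abelian subalgebra and a subalgebra of class $\leq c-1$. So
$H^{(d_{c-1})}\subset T_1$. Finally, $L^{(2c-1)}\subset H$
by~\eqref{eqjdepth}.
\end{proof}

Put $M_j=Z^j\cdot L$. These spaces are $K$-submodules of $L$.

\begin{lem}\label{lemabel2}
The subalgebra $M_3+K$ has derived length at most $c+2$.
\end{lem}
\begin{proof}
For $z\in Z$ write $zx=[z,x]$. The derivations so defined commute and
annihilate $K$, so that $zx=zPx$. Let $z,z'\in Z$ and $x,x'\in L$.
Applying $z$ to $[Px,Px']=0$, we get
\begin{equation}\label{eqone}
[Qzx,Px']+[Px,Qzx']=0.
\end{equation}
Replace $x$ by $z'x$ in~\eqref{eqone}. The first term becomes symmetric
in $z$ and $z'$, whence $[Pz'x,Qzx']=[Pzx,Qz'x']$. Applying $z'$
to~\eqref{eqone} instead, we get $[Qzx,z'x']=-[z'x,Qzx']$. Therefore
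\begin{equation}\label{eqito}
[zx,z'x']=[Pzx,Qz'x']+[Qzx,z'x']=-[Qz'x,Qzx'].
\end{equation}

In particular $[M_1,M_1]\subset K$, and so
\begin{equation}\label{eqskew}
[zm,m']=-[m,zm']\qquad\text{for }m,m'\in M_1.
\end{equation}
For $x,x'\in M_1$ this gives $[zx,z'x']=[z'x,zx']$. Together
with~\eqref{eqito}, it yields
\begin{equation}\label{eqsquare}
[m,m']=-[Qm,Qm']\qquad\text{for }m,m'\in M_2.
\end{equation}
Expanding $[m-Qm,m'-Qm']=0$ and using~\eqref{eqsquare}, we obtain
$[Qm,m']=[Qm',m]$.

Denote by $q(m)$ the operator $\ad Qm$ on $M_2$. It commutes with $Z$,
and $q(m)m'=q(m')m$. Hence
\begin{equation*}
q(zm)m'=q(m')zm=z\,q(m')m=z\,q(m)m'.
\end{equation*}
By~\eqref{eqsquare}, both $[zm,m']$ and $[m,zm']$ then act on $M_2$ as
$-z\,[q(m),q(m')]$. By~\eqref{eqskew} these two actions are opposite.
Since the characteristic is not two, they vanish. This means that
$[[M_2,M_2],M_3]=0$.

Thus $M_3+[M_3,M_3]$ is an ideal of $M_3+K$ of class $\leq2$. The
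quotient by it is an image of $K$, and has derived length at most $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmabel}]
Apply Lemma~\ref{lemabel1} in turn to $L$, to $M_1+K$ and to $M_2+K$,
and then apply Lemma~\ref{lemabel2}. We see that we may take
\begin{equation*}
d_c=3(2c-1+d_{c-1})+c+2=3d_{c-1}+7c-1.
\end{equation*}
For $c\geq1$ this gives $d_c+4c+5\leq3\bigl(d_{c-1}+4(c-1)+5\bigr)$.
Hence $d_c+4c+5\leq6\cdot3^c$.
\end{proof}

\section{Discussion}\label{secdiscuss}

Goto's theorem~\cite{goto} belongs to the structure theory of
finite-dimensional Lie algebras. Kostrikin~\cite{kostrikin} returned
to the subject and drew attention to the modular case, which was
settled in~\cite{panyukov, zusmanovich, petravchuk88}. Without an
assumption on the dimension, the basic known fact is the Lie version
of It\^o's theorem, for two Abelian summands. Formula~\eqref{eqito} is
It\^o's calculation, carried out with the centre of $K$ in place of an
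Abelian factor. The closest earlier work known to us is that of
Petravchuk~\cite{petravchuk91}, who proved solvability in
characteristic different from two when one summand is Abelian and the
other is nilpotent and satisfies additional restrictions.
Theorem~\ref{thmabel} needs no such restrictions, and in
characteristic zero Theorem~\ref{thmmain} drops commutativity as well.

From~\cite{voronov} we have taken the description of a decomposed Lie
algebra by a projector; the coefficients in~\eqref{eqtaylor} have the
form of that paper's derived brackets. We do not use the higher Jacobi
identities proved there. Projectors on non-Abelian subalgebras are
proposed at the end of~\cite{voronov}, and the corresponding homotopy
algebras were constructed by Bandiera~\cite{bandiera}. For our purpose
the unsymmetrized brackets suffice. Formula~\eqref{eqtaylor} is the
induced-module form of the classical realization of a transitive Lie
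algebra by formal vector fields; see Blattner~\cite{blattner}.

Lemma~\ref{lemengel} is of the kind proved by Higgins~\cite{higgins}
for solvable Engel Lie rings. The use of Kreknin's theorem is modelled
on the work of Khukhro, Makarenko and Shumyatsky~\cite{kms}, where a
nilpotent subalgebra restricts the degrees of non-vanishing
commutators in a graded Lie ring. In our problem no grading is given.
It is produced from the operators $a^{(i)}$, and
Lemma~\ref{lemtorsion} shows that the blocks obtained from the single
generic element $b$ serve for all elements of $V$.

Our results do not settle every form of Kegel's question. In an odd
characteristic $p$, they cover the case of an Abelian summand and the
case $p>p_0(v,c)$. The remaining cases are open. The arguments that
fail there are the polarization in Lemma~\ref{lemengel} and the
passage from a grading by linear forms to a cyclic grading. Also, we
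have no estimate for $d(v,c)$ when both classes exceed one, since
$k_0$ comes from the ascending chain condition.

For groups, it was long expected that the derived length of a finite
product of two nilpotent subgroups does not exceed the sum of their
classes; see~\cite{afg}. Cossey and Stonehewer~\cite{cossey} disproved
this. As far as we know, it is still undecided whether any bound in
terms of the classes exists. Section~\ref{secappl} provides one where
a Lie correspondence is available. To go further, one would need a
substitute for the module $\cM$ in $p$-groups whose class is large
compared with $p$.

\end{document}
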